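\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{propn}[lemma]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tw}{\tilde{\omega}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Res}{\operatorname{Res}}

\title{\bf Logarithmic Vector-Valued Modular Forms and Zhu's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove modular invariance for vertex operator algebras with finite-dimensional Zhu algebra, without assuming $C_2$-cofiniteness, strong finite generation or unitarity. In their place we impose a growth condition, temperedness, which holds for every subquotient of a strongly finitely generated algebra of CFT type. The main result is that the trace functions of a tempered module are components of logarithmic vector-valued modular forms. It follows that a tempered rational vertex operator algebra has rational central charge, and that its character is a modular function on a congruence subgroup. We also obtain new cases of Zhu's conjecture. In particular, a holomorphic vertex operator algebra of CFT type is $C_2$-cofinite if, and only if, it is tempered.
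\end{abstract}

\section{Introduction}

The theory of logarithmic vector-valued modular forms was set up by Knopp and Mason \cite{KM} with conformal field theory in mind. The functions to which it is meant to apply are the traces
\begin{equation}\label{trace}
Z_M(u,\tau)=\tr_M u_0\,q^{L(0)-c/24},
\end{equation}
where $M$ is a module for a vertex operator algebra $V$ of central charge $c$, and $u_0$ is the zero mode of $u\in V$. That these are components of vector-valued modular forms is a theorem of Zhu \cite{Z}, refined in \cite{DLM2} and extended to the logarithmic case by Miyamoto \cite{M}. All three papers assume that $V$ is $C_2$-cofinite. Zhu conjectured that this assumption is redundant when $V$ is rational. Behind the conjecture lies the question whether finiteness of the representation theory, as measured by the Zhu algebra $A(V)$, already forces modular invariance.

\bigskip
The conjecture has very recently been proved under each of two supplementary hypotheses. One is that $V$ is of CFT type and strongly finitely generated (\cite{P1}, \cite{P2}, \cite{P3}); the other is that $V$ is unitary \cite{P4}. Whether rationality implies strong finite generation is left open in \cite{P2}. If $V$ may need infinitely many strong generators, the usual route to modular invariance is closed, because it starts from a modular differential equation that is produced by a Noetherian argument.

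\bigskip
Here we prove modular invariance without first finding a differential equation. We call a module \emph{tempered} if its graded dimensions are $\exp(o(n/\log n))$ and the eigenvalues of products of modes obey polynomial bounds (Subsection 2.2). No inner product is involved. Strongly finitely generated algebras of CFT type are tempered. Unlike strong finite generation, temperedness passes to all graded subalgebras and subquotients, and so to commutants, fixed-point subalgebras and kernels of screening operators. Our main result (Theorem \ref{main}) is that \emph{if $A(V)$ is finite-dimensional, the trace functions of every tempered module are components of logarithmic vector-valued modular forms}. The algebra need not be simple, self-dual or rational.

\bigskip
The proof occupies Subsections 3.1--3.3. Let $P$ be the minimal polynomial of $\omega-c/24$ in $A(V)$, and let $H=L(0)-c/24$. Then $P(H)P(H-1)\cdots P(H-m+1)$ is a sum of products of modes, each of which lowers the degree by at least $m$ before restoring it. On any torus such a product carries a factor $|q|^{m/2}$. We apply this to a modular transform $f$ of (\ref{trace}), estimating the correlation functions that arise by means of the original trace. The estimates allow $m$ to be exponentially large in $\Im(\tau)$. The outcome is that a fixed combination of translates $f(\tau+n)$ decays doubly exponentially, and therefore vanishes. This is exactly the circumstance in which \cite{KM} provides a logarithmic $q$-expansion.

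\bigskip
The rest of the paper contains applications. In Subsection 3.4 we obtain rationality of the central charge, the congruence property, and a gap in the possible rates of growth. In Section 4 we combine the main result with the free module theorem for vector-valued modular forms in order to bound the weights of strong generators. This proves Zhu's conjecture for tempered, simple, self-dual algebras of CFT type whose irreducible modules are $C_1$-cofinite (Theorem \ref{zhuconj}), and in particular for all tempered holomorphic algebras of CFT type.

\bigskip
We do not prove Zhu's conjecture in full. We do not know whether a rational algebra must be tempered, although for algebras of CFT type the conjecture implies this. Nor have we removed the $C_1$-condition on modules from Theorem \ref{zhuconj}. That condition plays no part in the proof of modular invariance.

\section{Tempered modules and correlation functions}

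\subsection{Notation}

Let $\Gamma=SL_2(\Z)$, with its usual generators $S,T$ and cocycle $J(\gamma,\tau)$, so that $J(S,\tau)=\tau$. We write $\tau=x+iy\in\HH$, $q=e^{2\pi i\tau}$, $\theta=q\,d/dq$ and $\N=\{0,1,\ldots\}$. On functions, $T$ acts by $\tau\mapsto\tau+1$. The letter $C$ denotes a positive constant that may change from line to line.

A \emph{logarithmic $q$-expansion} is a series
\begin{equation}\label{logexp}
f(\tau)=\sum_\mu a_\mu(\tau)q^\mu
\end{equation}
in which $\mu$ ranges over finitely many cosets of $\Z$ in $\C$, and the $a_\mu$ are polynomials of bounded degree. It is \emph{meromorphic at infinity} if the real parts of the exponents that occur are bounded below. Given $\rho:\Gamma\to GL_p(\C)$, a \emph{logarithmic vector-valued modular form} of weight $k$ is, in this paper, a holomorphic map $G:\HH\to\C^p$ with $G(\gamma\tau)=J(\gamma,\tau)^k\rho(\gamma)G(\tau)$ whose components are meromorphic at infinity.

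Suppose that $f$ is holomorphic in $\HH$ and $\Pi(T)f=0$, where $\Pi$ is a polynomial of degree $d$ with $\Pi(0)\neq0$. Then $f$ has a unique expansion (\ref{logexp}), and $\deg a_\mu<d$ (\cite{KM}, Theorem 2.2). Moreover, for $y\ge1$ each coefficient of the polynomial $a_\mu$ is bounded by
\begin{equation}\label{coeffbound}
Ce^{Cy}\sup_{0\le x\le d}|f(x+iy)|,
\end{equation}
where $C$ depends only on $\Pi$ and $\mu$. Indeed, write the companion matrix of $\Pi$ as $e^{2\pi iL}$. Then $q^{-L}(f(\tau),\ldots,f(\tau+d-1))^t$ is periodic, and (\ref{coeffbound}) follows from the integral formula for its Fourier coefficients.

\bigskip
Throughout, $V=\bigoplus_{n\ge0}V_n$ is a vertex operator algebra with $\dim V_n<\infty$, and $Y(u,t)=\sum u_{(n)}t^{-n-1}$. It is of \emph{CFT type} if $V_0=\C\one$. Unless qualified, a \emph{module} is a nonzero $V$-module $M=\bigoplus_{n\ge0}M(n)$ in which $M(n)$ is finite-dimensional and $L(0)$ acts on it as the scalar $h_M+n$. We call $n$ the \emph{level}. For homogeneous $u$ set $u_j=u_{(\wt u-1+j)}$, and extend linearly. Thus $u_j$ lowers the level by $j$.

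We also use Zhu's second vertex operator algebra structure
\[
Y[u,t]=Y(e^{tL(0)}u,e^t-1)=\sum u[n]t^{-n-1},
\]
with conformal vector $\tw=\omega-\frac c{24}\one$, Virasoro operators $L[n]$ and weight spaces $V_{[k]}$. The two gradings define the same increasing filtration of $V$, and a primary vector of weight $k$ lies in $V_{[k]}$. Zhu's products are
\begin{equation}\label{products}
u*v=\Res_t\frac{e^t}{e^t-1}Y[u,t]v,\qquad u\circ v=\Res_t\frac{e^t}{(e^t-1)^2}Y[u,t]v.
\end{equation}
The Zhu algebra is $A(V)=V/O(V)$ with product $*$, where $O(V)$ is the span of the vectors $u\circ v$. The class $[\tw]$ is central. If $V$ is \emph{rational}, i.e.\ its admissible modules are completely reducible, then $A(V)$ is finite-dimensional and semisimple, and its simple modules are the lowest levels $N(0)$ of the irreducible $V$-modules $N$ (\cite{Z}, \cite{DLM1}).

\subsection{Tempered modules}

A \emph{word} of length $r$ is a product $u^1_{j_1}\cdots u^r_{j_r}$. Applied to $M(n_0)$, it passes through the levels $n_0,\ n_0-j_r,\ \ldots,\ n_0-\sum j_i$. The largest of these is its \emph{height}. If $\sum j_i=0$ we obtain an endomorphism of $M(n_0)$, which we call a \emph{cycle}.

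\begin{defn}
The module $M$ is \emph{tempered} if the following hold.

\smallskip\noindent
(T1) $\dim M(n)\le\exp(o(n/\log n))$ as $n\to\infty$.

\smallskip\noindent
(T2) For each finite set $X\subseteq V$ there is a constant $B$ such that the eigenvalues of every cycle of length $r$ and height at most $n$, with all $u^i\in X$, have absolute value at most $(n+2)^{Br}$.

\smallskip\noindent
We say that $V$ is tempered if it is tempered as a module over itself.
\end{defn}

Condition (T2) is a weak, norm-free version of the polynomial energy bounds of \cite{CKLW}. Both conditions involve only the grading and the modes. They persist when we restrict to a graded subalgebra, whatever its conformal vector, and when we pass to a graded subquotient. The next result therefore supplies all the examples named in the Introduction.

\begin{propn}\label{fg}
Suppose that $V$ is of CFT type and strongly finitely generated, and that $M$ is generated by $M(0)$. Then $M$ is tempered.
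\end{propn}

\begin{proof}
Let $X$ be a finite set of homogeneous strong generators, with weights between $1$ and $k_0$. In this proof words are formed from $X$, and the \emph{weight} of a word is the sum of the weights of its vectors.

Fix $v\in V_k$. By the formula for normally ordered products, a mode of $v$ acting between levels at most $n$ is a linear combination of words of weight at most $k$ and height at most $n+k$. (In each of these words the modes $u_{(i)}$ with $i\ge0$ act first, and together raise the level by at most $k$; the remaining modes all raise it.) The absolute values of the coefficients add up to at most a fixed power of $n+2$.

Suppose that a word of weight $w$ and height at most $n$ contains adjacent letters $u_iu'_j$ with $i\ge j$. Interchanging them does not increase the height. By the commutator formula and the last paragraph, there is a constant $C_0$ such that the error is a combination of words of weight at most $w-1$ and height at most $n+C_0$, with coefficients of total absolute value at most $(n+2)^{C_0}$. In particular, $M$ is spanned by ordered words in raising modes applied to $M(0)$. Hence $\dim M(n)\le Ce^{C\sqrt n}$, and (T1) holds.

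For (T2) it is now enough to find, for each $n$, a norm on $M$ in which the modes of elements of $X$, acting between levels at most $n$, are bounded by a fixed power of $n+2$. Fix a norm on $M(0)$, and let $C_1\ge1$ bound the zero modes of $X$ on $M(0)$. Set
\[
D=k_0(n+1),\qquad A=C_1+2D^2(n+C_0D+2)^{C_0}.
\]
Give $M$ the largest norm such that $\|Wb\|\le A^w\|b\|$ for all $b\in M(0)$ and all words $W$ of weight $w$ in raising modes. This is a norm because only finitely many such words reach a given level.

We claim that $\|Wb\|\le2A^w\|b\|$ for \emph{any} word $W$ of weight $w\le D$ and height at most $n+C_0(D-w)$. Use induction on $w$. At most $D^2$ interchanges make the indices of $W$ nondecreasing. The ordered word contributes at most $A^w\|b\|$, and by induction the errors contribute at most
\[
D^2(n+C_0D+2)^{C_0}\cdot2A^{w-1}\|b\|\le A^w\|b\|.
\]
This proves the claim. A word in raising modes that reaches a level at most $n$ has weight at most $k_0n$. So the claim shows that for $u\in X$, each $u_j$ has norm at most $2A^{k_0}$ between levels at most $n$.
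\end{proof}

\subsection{Correlation functions on the torus}

The following notion is essentially that of \cite{Z}, Section 4.1.

\begin{defn}
A \emph{system of correlation functions} is a family of meromorphic functions $F(u^1,z_1;\ldots;u^r,z_r;\tau)$ on $\C^r\times\HH$, $r\ge1$, multilinear in the $u^i\in V$, with these properties.

\smallskip\noindent
(F1) $F$ is symmetric in the pairs $(u^i,z_i)$, periodic in each $z_i$ with respect to $\Z+\Z\tau$, and holomorphic where the $z_i$ are distinct modulo this lattice.

\smallskip\noindent
(F2) The Laurent expansion of $F$ at $z_1=z_2$ is $F(Y[u^1,2\pi i(z_1-z_2)]u^2,z_2;\ldots;\tau)$. Replacing $u^1$ by $L[-1]u^1$ has the effect of $(2\pi i)^{-1}\partial/\partial z_1$.

\smallskip\noindent
(F3) If $\Im(z_0)<\Im(z_i)<\Im(z_0)+y$ for $1\le i\le r$, then
\[
\theta F(u^1,z_1;\ldots;\tau)=\int_{z_0}^{z_0+1}F(\tw,z;u^1,z_1;\ldots;\tau)\,dz .
\]
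\end{defn}

By (F1) the one-point functions do not depend on $z_1$, and we write them as $F(u,\tau)$. By (F2) they determine $F$. For $u^i\in V_{[k_i]}$, $k=\sum k_i$ and $J=J(\gamma,\tau)$, set
\[
(F|\gamma)(u^1,z_1;\ldots;\tau)=J^{-k}F(u^1,z_1/J;\ldots;\gamma\tau).
\]

\begin{lemma}
This defines a right action of $\Gamma$ on systems of correlation functions.
\end{lemma}

\begin{proof}
Only (F3) for $F|S$ needs comment. Let $t(z)=F(\tw,z;u^1,z_1;\ldots;\tau)$, and integrate $zt(z)$ around a period parallelogram with corner $z_0$ that contains the $z_i$. By (F2) and (F3),
\[
\int_{z_0}^{z_0+\tau}t(z)\,dz=\tau\theta F+\frac1{2\pi i}\Big(k+\sum z_i\frac{\partial}{\partial z_i}\Big)F.
\]
Take $\tau=-1/\sigma$ and multiply by $-\sigma^{-k-1}$. The result is (F3) for $F|S$ at the points $\sigma z_i$ and modulus $\sigma$.
\end{proof}

Now let $M$ be tempered. Set $u(z)=\sum_ju_je^{-2\pi ijz}$, $y_i=\Im(z_i)$, and
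\begin{equation}\label{FM}
F_M(u^1,z_1;\ldots;u^r,z_r;\tau)=\tr_Mu^1(z_1)\cdots u^r(z_r)q^{L(0)-c/24}
\end{equation}
in the region
\begin{equation}\label{region}
y_1<y_2<\cdots<y_r<y_1+y.
\end{equation}
We measure the size of $M$ by the nonincreasing function
\[
\Theta(y)=\sup_n\ \dim M(n)e^{-\pi ny}.
\]

\begin{lemma}\label{first}
The series (\ref{FM}) converges in (\ref{region}). Let $X\subseteq V$ be finite. There is a constant $C$ such that if all $u^i\in X$, and $0<g\le1$ is a lower bound for the $r$ gaps in (\ref{region}), then
\[
|F_M|\le|q^{h_M-c/24}|\,\Theta(y)\,(2r/g)^{Cr}.
\]
\end{lemma}

\begin{proof}
Let $g_1,\ldots,g_r$ be the gaps, so that $\sum g_i=y$. Apart from the factor $q^{h_M-c/24}$, (\ref{FM}) is a sum over $(n_1,\ldots,n_r)\in\N^r$ of the trace of the cycle through these levels, multiplied by a number of absolute value $e^{-2\pi\sum g_in_i}$. Let $n_-$ and $n_+$ be the least and greatest of the $n_i$. The trace may be computed on $M(n_-)$, so it is bounded by $\dim M(n_-)(n_++2)^{Br}$. Also
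\[
2\sum g_in_i\ge yn_-+\tfrac12gn_++\tfrac12g\sum n_i .
\]
The sum is therefore at most
\[
\Theta(y)\cdot\sup_n\,(n+2)^{Br}e^{-\pi gn/2}\cdot(1-e^{-\pi g/2})^{-r},
\]
and the Lemma follows.
\end{proof}

Zhu's recursion formulas express (\ref{FM}) through one-point functions and Weierstrass functions. They are formal identities, valid for every module. Once convergence is known, they continue (\ref{FM}) to a system of correlation functions (\cite{Z}, Sections 4.2--4.3; see also \cite{MT}). In this part of Zhu's work $C_2$-cofiniteness serves only to prove convergence, which we have from Lemma \ref{first}. Thus $F_M$, and with it every $F_M|\gamma$, is a system of correlation functions, and $F_M(u,\tau)=Z_M(u,\tau)$.

\subsection{Fourier coefficients}

For any system $F$ and any formal word, define
\begin{equation}\label{fourier}
\langle u^1_{j_1}\cdots u^r_{j_r}\rangle=\int_{[0,1]^r}F(u^1,z_1;\ldots;u^r,z_r;\tau)\,e^{2\pi i\sum j_lz_l}\,dx_1\cdots dx_r,
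\end{equation}
where $z_l=x_l+iy_l$ and the $y_l$ satisfy (\ref{region}). This function of $\tau$ is independent of the choice of the $y_l$. If $F=F_M$ then $\langle W\rangle=\tr_MWq^{L(0)-c/24}$. We do not yet know that $F_M|\gamma$ has anything to do with a module, but its Fourier coefficients obey the same rules. Write $H=\tw_0$.

\begin{lemma}\label{rules}
For every word $W$,
\begin{equation}\label{kms}
\langle HW\rangle=\theta\langle W\rangle,\qquad\langle u_{-j}W\rangle=q^j\langle Wu_{-j}\rangle.
\end{equation}
The following identities hold inside $\langle\ \rangle$, with arbitrary words on either side, and the series converge absolutely:
\begin{align}
[u_j,v_l]&=\sum_{s\ge0}\frac{j^s}{s!}(u[s]v)_{j+l},\qquad[H,v_l]=-lv_l,\qquad\one_0=1,\label{comm}\\
(u*v)_0&=u_0v_0+\sum_{j\ge1}(u_{-j}v_j+v_{-j}u_j),\label{star}\\
(u\circ v)_0&=\sum_{j\ge1}j\,(u_{-j}v_j-v_{-j}u_j).\label{circ}
\end{align}
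\end{lemma}

\begin{proof}
The first equality in (\ref{kms}) is (F3), and the second comes from the substitution $z_1\mapsto z_1+\tau$. For the others, let $u,v$ be inserted at $z,z'$, and put $t=2\pi i(z-z')$. Let $K(t)$ be $e^{jt}$ or one of the two kernels in (\ref{products}). Integrate $KF$ in $z$ along horizontal circles just below and just above $z'$, and subtract. By (F2) the difference is the insertion of $\Res_tK(t)Y[u,t]v$ at $z'$. On the two circles $K$ has uniformly convergent expansions in powers of $e^{-t}$ and $e^t$ respectively. Integrating these term by term gives the identities. The last two in (\ref{comm}) use $\tw[0]=L[-1]$ and $Y[\one,t]=1$.
\end{proof}

\section{Modular invariance}

In this Section $M$ is tempered. Until Subsection 3.4 we assume that $P([\tw])=0$ in $A(V)$ for some polynomial
\[
P(t)=(t-\lambda_1)\cdots(t-\lambda_d).
\]
This is automatic if $A(V)$ is finite-dimensional. Set $\Lambda=\{\lambda_1,\ldots,\lambda_d\}$ and
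\[
P_m(t)=\prod_{k=0}^{m-1}P(t-k),\qquad\Pi(t)=\prod_{l=1}^d(t-e^{2\pi i\lambda_l}).
\]

\subsection{A formal identity}

Evaluate $P$ at $\tw$ using the products $\tw*(\tw*(\cdots))$. The resulting vector is a finite sum of vectors $u\circ v$. Taking zero modes and using (\ref{star}) and (\ref{circ}), we obtain an identity
\begin{equation}\label{basic}
P(H)=\sum_\nu\sum_{j\ge1}j^{\alpha_\nu}H^{\beta_\nu}a^\nu_{-j}b^\nu_j
\end{equation}
in the sense of Lemma \ref{rules}. Here $\nu$ ranges over a \emph{finite} set, $a^\nu,b^\nu\in V$, $\alpha_\nu\in\{0,1\}$ and $0\le\beta_\nu<d$. The point of the next Lemma is that (\ref{basic}) can be iterated without introducing any further vectors.

\begin{lemma}\label{iterate}
For $m\ge1$ we have, in the same sense,
\begin{equation}\label{Pm}
P_m(H)=\sum Q(H)\,a^{\nu_1}_{-j_1}\cdots a^{\nu_s}_{-j_s}\,b^{\nu_s}_{j_s}\cdots b^{\nu_1}_{j_1}.
\end{equation}
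The sum is over all sequences $(\nu_1,j_1),\ldots,(\nu_s,j_s)$ with $j_i\ge1$ whose partial sums $k_i=j_1+\cdots+j_i$ satisfy $k_{s-1}<m\le k_s$. With $k_0=0$, the polynomial attached to such a sequence is
\[
Q(t)=\prod_{i=1}^sj_i^{\alpha_{\nu_i}}(t-k_{i-1})^{\beta_{\nu_i}}\prod_{\substack{0\le k<m\\k\ne k_0,\ldots,k_{s-1}}}P(t-k).
\]
\end{lemma}

\begin{proof}
The case $m=1$ is (\ref{basic}). Multiply (\ref{Pm}) on the left by $P(H-m)$. The terms with $k_s>m$ then have the required form. In each of the finitely many terms with $k_s=m$, (\ref{comm}) gives
\[
(H-m)\,a^{\nu_1}_{-j_1}\cdots a^{\nu_s}_{-j_s}=a^{\nu_1}_{-j_1}\cdots a^{\nu_s}_{-j_s}\,H.
\]
So the new factor moves to the middle of the word, where it becomes $P(H)$. Substitute (\ref{basic}), and move the powers of $H$ back to the left.
\end{proof}

Each $Q$ has degree at most $dm$, and the absolute values of its coefficients add up to at most $2^{k_s}(Cm)^{dm}$. There are at most $C^k$ sequences with $k_s=k$.

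\subsection{Estimates for $F_M|\gamma$}

Lemma \ref{first} applies to points with well separated imaginary parts. A modular transformation destroys this property, so we first replace it by one that is preserved.

\begin{lemma}\label{second}
Let $X\subseteq V$ be finite. There is a constant $C$ such that if all $u^i\in X$, $0<\delta\le\min(y,1)$, and the $z_i$ are at mutual distance at least $\delta$ modulo $\Z+\Z\tau$, then
\[
|F_M(u^1,z_1;\ldots;u^r,z_r;\tau)|\le|q^{h_M-c/24}|\,\Theta(y)\,(2r/\delta)^{Cr}.
\]
\end{lemma}

\begin{proof}
Choose points $z_i'$ independently and uniformly at random in the discs of radius $\delta/4$ about the $z_i$. Since $F_M$ is holomorphic on this polydisc, $\log|F_M|$ at the center is at most the mean of $\log|F_M|$ at $(z_i')$.

Let $g$ be the least of $1$, $y$ and the distances between the numbers $\Im(z_i')$ in $\mathbb{R}/y\Z$. If $g>0$, then by (F1) we may translate and reorder the points so that Lemma \ref{first} applies with this $g$. Each $\Im(z_i')$ has density at most $3/\delta$, supported in an interval of length less than $y$. Hence $g<t$ with probability at most $3r^2t/\delta$. It follows that the mean of $\log(1/g)$ is at most $1+\log(3r^2/\delta)$, and this gives the stated bound.
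\end{proof}

\begin{propn}\label{decay}
Let $u\in V$, $\gamma\in\Gamma\setminus\pm\langle T\rangle$ and $f(\tau)=(F_M|\gamma)(u,\tau)$. There is $\kappa>0$ such that, for all large $y$ and $m=\lceil e^{\kappa y}\rceil$,
\[
|(P_m(\theta)f)(x+iy)|\le\exp(-e^{\kappa y})\qquad(|x|\le y).
\]
\end{propn}

\begin{proof}
Form the coefficients (\ref{fourier}) for $F=F_M|\gamma$, and let $m\ge1$ be arbitrary for now. By (\ref{kms}),
\[
P_m(\theta)f=\langle P_m(H)u_0\rangle.
\]
Lemma \ref{iterate} expresses this through the words
\[
W=H^l\,a^{\nu_1}_{-j_1}\cdots a^{\nu_s}_{-j_s}\,b^{\nu_s}_{j_s}\cdots b^{\nu_1}_{j_1}\,u_0,
\]
whose length is at most $R=(d+3)m$. Assume $y\ge6$. In (\ref{fourier}) take $y_i=i/R$ if the $i$th letter is an $H$ or an $a$, and $y_i=y/2+1+i/R$ otherwise. The exponential factor in (\ref{fourier}) then has absolute value at most $e^{-\pi k_sy}$, and the points are at mutual distance at least $1/R$ modulo $\Z+\Z\tau$.

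Let $J=J(\gamma,\tau)$. For $|x|\le y$ we have $y\le|J|\le Cy$. Thus $\gamma\tau$ is bounded and $\Im(\gamma\tau)\ge1/(Cy)$. The points $z_i/J$ are at mutual distance at least $1/(CRy)$ modulo $\Z+\Z\gamma\tau$. Apply Lemma \ref{second} at $\gamma\tau$, taking for $X$ the $L[0]$-homogeneous components of $u,\tw,a^\nu,b^\nu$. We find that
\[
|\langle W\rangle|\le\Theta(1/(Cy))\,(my)^{Cm}e^{-\pi k_sy}.
\]
Now sum over the words, using the remarks after Lemma \ref{iterate}. For $y$ larger than a constant independent of $m$, the sum over $k_s\ge m$ is dominated by a geometric series, and
\begin{equation}\label{keyest}
|P_m(\theta)f(\tau)|\le\Theta(1/(Cy))\,\big((my)^Ce^{-\pi y}\big)^m.
\end{equation}

Let $\epsilon>0$. By (T1), if $\eta$ is small then $\dim M(n)\le e^{\pi n\eta}$ for all $n\ge e^{\epsilon/\eta}$. Also $\dim M(n)\le Ce^n$ for all $n$. Hence $\log\Theta(\eta)\le C+e^{\epsilon/\eta}$, and so $\log\Theta(1/(Cy))\le e^{o(y)}$.

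Finally, with $C$ as in (\ref{keyest}), take $\kappa=1/C$ and $m=\lceil e^{\kappa y}\rceil$. For large $y$ we have $(my)^Ce^{-\pi y}\le e^{-2}$ and $\Theta(1/(Cy))\le e^m$. So (\ref{keyest}) is at most $e^{-m}$.
\end{proof}

\subsection{$q$-expansions of the transformed functions}

\begin{propn}\label{expansion}
For all $u\in V$ and $\gamma\in\Gamma$, the function $f(\tau)=(F_M|\gamma)(u,\tau)$ has an expansion (\ref{logexp}) with $\deg a_\mu<d$ and all exponents in $\Lambda+\N$.
\end{propn}

\begin{proof}
If $\gamma\in\pm\langle T\rangle$ this is clear, because the lowest nonzero level of $M$ is an $A(V)$-module. In the remaining cases Proposition \ref{decay} is available.

For any holomorphic $f$ and any $\lambda\in\C$, apply Taylor's formula with integral remainder to $q^{-\lambda}f$, in the variable $q$, along a circle about $q=0$. Since $q^m(d/dq)^m=\prod_{k<m}(\theta-k)$, this gives
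\begin{multline*}
f(\tau+1)-e^{2\pi i\lambda}f(\tau)\\
=\frac{2\pi i}{(m-1)!}\int_0^1e^{2\pi i\lambda(1-t)}(e^{-2\pi it}-1)^{m-1}\Big(\prod_{k=0}^{m-1}(\theta-\lambda-k)f\Big)(\tau+t)\,dt.
\end{multline*}
The kernel, including the factorial, is bounded independently of $m$. Using the formula once for each $\lambda_l$, we see that $g=\Pi(T)f$ satisfies
\[
|g(\tau)|\le C\sup_{0\le t\le d}|(P_m(\theta)f)(\tau+t)|
\]
for \emph{every} $m$, with $C$ independent of $m$. By Proposition \ref{decay}, $|g(\tau)|\le C\exp(-e^{\kappa y})$ in a half-strip $|x|\le\pi/\kappa$, $y\ge y_0$.

We now use the Phragm\'en--Lindel\"of argument. Let $K$ bound $|g|$ in the half-strip, and for $A>0$ consider $g(\tau)\exp(Ae^{-i\kappa\tau/2})$. This function tends to $0$ as $y\to\infty$. It is bounded by $K$ on the vertical sides and by $K\exp(Ae^{\kappa y_0/2})$ on the base. By the maximum principle,
\[
|g(iy)|\le K\exp\big(A(e^{\kappa y_0/2}-e^{\kappa y/2})\big)\qquad(y>y_0).
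\]
Letting $A\to\infty$ shows that $g=0$. Thus $\Pi(T)f=0$, and $f$ has an expansion (\ref{logexp}) with $\deg a_\mu<d$.

It remains to locate the exponents. Suppose that $\mu\notin\Lambda+\N$ and that $a_\mu$ has leading coefficient $\alpha\neq0$. The function $P_m(\theta)f$ is also annihilated by $\Pi(T)$, and its corresponding coefficient is $P_m(\mu)\alpha$. The numbers $|P_m(\mu)|$ are bounded away from $0$. But (\ref{coeffbound}) and Proposition \ref{decay} give
\[
|P_m(\mu)\alpha|\le Ce^{Cy}\exp(-e^{\kappa y}),\qquad m=\lceil e^{\kappa y}\rceil,
\]
which is impossible for large $y$.
\end{proof}

Let $\mathcal F$ be the span of the systems $F_M|\gamma$, $\gamma\in\Gamma$. By a \emph{symmetric functional} on $A(V)$ we mean a linear functional that vanishes on commutators.

\begin{lemma}\label{finite}
(a) If the space of symmetric functionals on $A(V)$ is finite-dimensional, then so is $\mathcal F$.

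\noindent
(b) Suppose that $V$ is rational and $F\in\mathcal F$. There are constants $s_N$, indexed by the irreducible modules, such that for all $u,v\in V$ and $j\in\Z$ we have equalities of formal series
\[
F(u,\tau)=\sum_Ns_NZ_N(u,\tau),\qquad\langle u_{-j}v_j\rangle=\sum_Ns_N\tr_Nu_{-j}v_jq^{L(0)-c/24}.
\]
\end{lemma}

\begin{proof}
We follow Zhu's analysis of leading coefficients. By (\ref{kms}) and (\ref{comm}),
\begin{equation}\label{twopt}
\langle u_{-j}v_j\rangle=\frac{q^j}{1-q^j}\sum_{s\ge0}\frac{j^s}{s!}F(v[s]u,\tau)\qquad(j\ne0),
\end{equation}
while $\langle u_0v_0\rangle=\langle v_0u_0\rangle$. Substitution in (\ref{star}) and (\ref{circ}) gives
\begin{equation}\label{congr}
F(u\circ v,\tau)\equiv0,\quad F(u*v,\tau)\equiv F(v*u,\tau),\quad F(\tw*u,\tau)\equiv\theta F(u,\tau).
\end{equation}
Here the two sides differ by a finite sum of one-point functions, with coefficients in $q\C[[q]]$ that do not depend on $F$.

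By Proposition \ref{expansion} we may write $F(u,\tau)=\sum_{\mu\in\Lambda+\N}F_\mu(u)q^\mu$, where $F_\mu(u)$ is a polynomial in $\tau$ of degree less than $d$. Call $\mu$ \emph{initial} if $F_{\mu-n}=0$ for all $n\ge1$. For such $\mu$, (\ref{congr}) shows that the coefficients of $F_\mu$ are symmetric functionals on $A(V)$, and that $F_\mu(\tw*u)=(\mu+\theta)F_\mu(u)$. Hence $P(\mu+\theta)F_\mu=0$, so that $F_\mu=0$ unless $\mu\in\Lambda$.

Order $\Lambda$ by increasing real part. If $F_\mu=0$ for all $\mu\in\Lambda$ preceding $\lambda$, then $\lambda$ is initial. If $F_\mu=0$ for all $\mu\in\Lambda$, then $F=0$. Thus $\mathcal F$ has a finite filtration whose quotients embed in $d$ copies of the space of symmetric functionals. This proves (a).

The formal traces on any module satisfy the identities of Lemma \ref{rules}, and hence (\ref{twopt}) and (\ref{congr}). So the last two paragraphs also apply to the difference of $F$ and a combination of the $Z_N$. If $V$ is rational, the minimal polynomial of $[\tw]$ has simple roots, so an initial coefficient $F_\lambda$ is independent of $\tau$. As $A(V)$ is semisimple, $F_\lambda$ is a combination of the traces on those $N(0)$ with $h_N-c/24=\lambda$. Subtract the corresponding combination of the $Z_N$, and proceed through $\Lambda$ in order. This yields the first formula in (b). The second follows from (\ref{twopt}) if $j\ne0$, and then from (\ref{star}) if $j=0$.
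\end{proof}

In case (a), choose a basis $F_1,\ldots,F_p$ of $\mathcal F$ and define $\rho$ by $F_i|\gamma=\sum_l\rho(\gamma)_{il}F_l$. Together with Proposition \ref{expansion}, this proves our main result.

\begin{thm}\label{main}
Let $V$ be a vertex operator algebra with $\dim A(V)<\infty$, and let $M$ be a tempered module. There are a representation $\rho:\Gamma\to GL_p(\C)$ and functions $F_1(u,\tau)=Z_M(u,\tau),F_2(u,\tau),\ldots,F_p(u,\tau)$, linear in $u$, such that
\[
(F_1(u,\tau),\ldots,F_p(u,\tau))^t
\]
is a logarithmic vector-valued modular form of weight $k$ with respect to $\rho$ whenever $u\in V_{[k]}$. Its exponents lie in $\Lambda+\N$, where $\Lambda$ is the spectrum of $[\tw]$. If $V$ is rational, each $F_i$ is a linear combination of the trace functions of irreducible modules, and $\rho(T)$ is semisimple. \qed
\end{thm}

The proof used only that $[\tw]$ is algebraic and that the symmetric functionals on $A(V)$ form a finite-dimensional space.

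\subsection{Further consequences}

\begin{cor}
Suppose that $\dim A(V)<\infty$ and that $M$ is tempered. Then $h_M-c/24$ is rational. In particular, $c$ is rational if $V$ is tempered. If $V$ is rational, then $Z_M(\one,\tau)$ is a modular function on a congruence subgroup.
\end{cor}

\begin{proof}
We adapt an argument of Anderson and Moore \cite{AM}. Let $\chi=Z_M(\one,\tau)$ and $a=h_M-c/24$, and let $\mathbf j$ be the modular invariant. By Theorem \ref{main} and the usual Wronskian construction, $\chi$ satisfies a linear differential equation in $d/d\mathbf j$ with coefficients in $\C(\mathbf j)$. Let $\sigma$ be a field automorphism of $\C$, and put $b=\sigma(a)-a$. Since $q^{-a}\chi$ and $\mathbf j$ have rational coefficients, $q^b\chi$ satisfies the conjugate equation.

Thus the $\Gamma$-translates of $\chi$ and $q^b\chi$ span finite-dimensional spaces, and the functions $e^{-2\pi ib/(\tau+n)}$, $n\in\Z$, lie in a finitely generated extension of $\C$. If $b\ne0$ these functions are algebraically independent, because each has an essential singularity at a point where the others are holomorphic. Hence $\sigma(a)=a$ for all $\sigma$, and $a\in\mathbb Q$.

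Now let $V$ be rational. For suitable positive integers $l$ and $n$, $\Delta^l\chi^n$ lies in $\Z[[q]]$ and is a component of a holomorphic vector-valued modular form on which $T$ acts semisimply. Such a component is a classical modular form (\cite{CDT}, Section 7.3). So $\chi$ is invariant under a subgroup of finite index. As its coefficients are integers, the unbounded denominators theorem \cite{CDT} shows that it is invariant under a congruence subgroup.
\end{proof}

The next result makes no assumption on $A(V)$.

\begin{cor}
Let $M$ be a tempered module for any $V$. Either $\dim M(n)\le Ce^{C\sqrt n}$ for some $C$, or else all but countably many complex numbers are lowest weights of irreducible admissible $V$-modules.
\end{cor}

\begin{proof}
If $[\omega]$ is algebraic, Proposition \ref{expansion} with $\gamma=S$ gives $Z_M(\one,i/y)=O(e^{Cy})$. Hence $\dim M(n)\le Ce^{Cy+2\pi n/y}$, and we take $y=\sqrt n$. Otherwise, the inverses of those elements $[\omega]-h$ that are invertible are linearly independent, so there are only countably many of them. For every other $h$, the central element $[\omega]-h$ annihilates a simple $A(V)$-module. This is the lowest level of an irreducible admissible $V$-module \cite{DLM1}.
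\end{proof}

\section{Strong generators and Zhu's conjecture}

In this Section $V$ is simple, rational and of CFT type. We also assume that it is self-dual, so that it has a nondegenerate invariant bilinear form with $(\one,\one)=1$. Let $V_+=\bigoplus_{n>0}V_n$. A module $N$ is \emph{$C_1$-cofinite} if the span $C_1(N)$ of the vectors $u_{(-1)}b$, with $u\in V_+$ and $b\in N$, has finite codimension. We are going to prove

\begin{thm}\label{zhuconj}
With these assumptions, $V$ is $C_2$-cofinite if, and only if, it is tempered and its irreducible modules are $C_1$-cofinite.
\end{thm}

Let $\mathcal D$ be the span of $L(-1)V$ and the vectors $u_{(-1)}v$ with $u,v\in V_+$. A graded complement to $\mathcal D$ strongly generates $V$ \cite{KL}. Our task is to bound the weight $\ell\ge3$ of a nonzero homogeneous vector $e$ orthogonal to $\mathcal D$. Such a vector satisfies
\begin{equation}\label{killed}
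u_je=0\qquad(u\in V_k,\ 1\le k<\ell,\ j\ge k).
\end{equation}
Indeed, the adjoint of $u_j$ is a combination of the modes $(L(1)^su)_{-j}$, and these map $V_{\ell-j}$ into $\mathcal D$. Also $L(1)e=0$. Hence $e$ is primary, and $e\in V_{[\ell]}$.

The first step is to show that $e$ acts trivially on low levels. The reduction modulo $C_1$ that we use is familiar from \cite{H}.

\begin{lemma}\label{vanish}
Suppose that $N$ and its contragredient $N'$ are $C_1$-cofinite. If $\ell$ is large enough, the mode of $e$ that maps $N(n_1)$ to $N(n_2)$ vanishes whenever $n_1+n_2<\ell$.
\end{lemma}

\begin{proof}
Grade $N'\otimes N$ by total level, and set $\psi(a\otimes b)=a(Y(e,1)b)$. For $u\in V_k$, $k\ge1$, define
\[
\hat u_j(a\otimes b)=u_j^ta\otimes b-a\otimes u_jb,\qquad R(u,j)=\sum_{i=0}^{2k-1}(-1)^i\binom{2k-1}i\hat u_{j+i},
\]
where $u_j^t$ is the transpose. The commutator formula says that
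\[
[u_j,Y(e,1)]=\sum_{i\ge0}\binom{j+k-1}iY(u_{(i)}e,1).
\]
If $k<\ell$, then by (\ref{killed}) this is a polynomial in $j$ of degree at most $2k-2$. So $\psi$ vanishes on the image of $R(u,j)$ whenever $k<\ell$.

If $j\le-k$, the term of highest level in $R(u,j)(a\otimes b)$ is $-a\otimes u_jb$. If $j'=j+2k-1\ge k$, it is $-u_{j'}^ta\otimes b$. The vectors $u_jb$ of this kind span $C_1(N)$, and the span of the vectors $u_{j'}^ta$ contains $C_1(N')$. Hence there is an integer $n_0$ with the following property: every vector of level $n>n_0$ is congruent to a sum of vectors of lower level, modulo images of operators $R(u,j)$ with $\wt u\le n$. It therefore suffices to show that $\psi$ vanishes on levels at most $n_0$.

The property just stated also shows that the images of all the $R(u,j)$ span a subspace of finite codimension. Let $E=\hat\omega_0-\hat\omega_{-1}$, and let $\xi$ run through a basis of the levels at most $n_0$. For each $\xi$ there is a nonzero polynomial $g_\xi$ such that $g_\xi(E)\xi$ lies in that subspace. These finitely many relations do not depend on $e$, and they involve only finitely many $u$. Thus $\psi(g_\xi(E)\xi)=0$ for large $\ell$. Finally, $[L(0)-L(-1),Y(e,1)]=\ell\,Y(e,1)$, so that $\psi\circ E=\ell\psi$. We conclude that $g_\xi(\ell)\psi(\xi)=0$, whence $\psi(\xi)=0$ for large $\ell$.
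\end{proof}

The second step limits the vanishing of a two-point function. For $0<\Im(z)<y$ put $q_1=e^{2\pi iz}$ and $q_2=q/q_1$. The \emph{order} of a power series in $q_1,q_2$ is the least total degree of a term that occurs in it. Let $\mathcal M=\C[E_4,E_6]$, and let $\wp,\wp'$ be the Weierstrass functions divided by $(2\pi i)^2,(2\pi i)^3$ respectively. We assign them weights $2$ and $3$. By the Weierstrass equation, the graded ring $\mathcal J=\C[\wp,\wp',E_4]$ contains $\mathcal M$.

\begin{lemma}\label{order}
A nonzero element of $\mathcal J$ of weight $k$ has order at most $k/3$.
\end{lemma}

\begin{proof}
Set $U=144\wp^2-E_4$. Up to terms of order at least $2$,
\[
\wp=\tfrac1{12}+q_1+q_2,\qquad\wp'=q_1-q_2,\qquad U=24(q_1+q_2).
\]
An element of weight $k$ is a combination of the monomials $\wp^{(k-3a-4b)/2}(\wp')^aU^b$. Their lowest terms are nonzero multiples of $(q_1-q_2)^a(q_1+q_2)^b$. These are linearly independent, and have degree $a+b\le k/3$.
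\end{proof}

To pass from scalar to vector-valued forms we use the free module theorem. Suppose that $\rho$ has dimension $p$ and $\rho(T)=e^{2\pi iL}$. Let $\mathcal H(\rho,L)$ be the graded space of forms $G$, of all integral weights, such that $q^{-L}G$ is holomorphic at $q=0$. Then \emph{$\mathcal H(\rho,L)$ is a free graded $\mathcal M$-module of rank $p$}. This is proved in \cite{MM} and \cite{KM} for the standard exponents when the eigenvalues of $\rho(T)$ have absolute value $1$, and in \cite{CF} in general.

Assume that $L$ commutes with $\rho(-I)$, and let $G_1,\ldots,G_p$ be a homogeneous basis. Then the matrix $q^{-L}(G_1,\ldots,G_p)$ is invertible at $q=0$. For otherwise there is a relation among its columns at $q=0$, with coefficients $c_i$ say. By considering $\rho(-I)$ we may assume that the weights involved have the same parity. Choose $g_i\in\mathcal M$ with constant term $1$ so that $\sum c_ig_iG_i$ is homogeneous. This form is divisible by $\Delta$ in $\mathcal H(\rho,L)$, and freeness forces all $c_i=0$.

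\begin{proof}[Proof of Theorem \ref{zhuconj}]
A $C_2$-cofinite algebra of CFT type is strongly finitely generated, and its irreducible modules are $C_1$-cofinite (\cite{KL}, \cite{ABD}). It is tempered by Proposition \ref{fg}.

For the converse, apply Theorem \ref{main} with $M=V$. Choose the basis $F_1,\ldots,F_p$ of $\mathcal F$ to consist of eigenvectors for $T$ and $-I$. Let $\mu_l$ be the element of $\Lambda$ of least real part such that $F_l|T=e^{2\pi i\mu_l}F_l$, and set $L=\operatorname{diag}(\mu_1,\ldots,\mu_p)$. For $u\in V_{[k]}$, the vector of one-point functions $F_l(u,\tau)$ is then an element of $\mathcal H(\rho,L)$ of weight $k$. Let $G_1,\ldots,G_p$ be a basis of $\mathcal H(\rho,L)$, with weights $k_1,\ldots,k_p$.

Let $e$ be as above, with $\ell$ so large that Lemma \ref{vanish} applies to each of the finitely many irreducible modules. Choose $v\in V_\ell$ with $(e,v)\ne0$, and let $e'\in V_{[\ell]}$ agree with $v$ modulo vectors of lower weight. Consider the column vector
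\[
\Phi(z,\tau)=\big(F_l(e,0;e',z;\tau)\big)_{1\le l\le p}.
\]
Since $e[2\ell-1]e'=(-1)^\ell(e,v)\one$ and $Z_V(\one,\tau)\ne0$, (F2) shows that $\Phi\ne0$.

As a function of $z$, $\Phi$ is elliptic with poles only at lattice points. The coefficient of $z^n$ in its Laurent expansion lies in $\mathcal H(\rho,L)$ and has weight $2\ell+n$. Removing the polar terms one at a time with monomials in $\wp$ and $\wp'$, we obtain
\[
\Phi=\sum_{i=1}^p\phi_iG_i,\qquad\phi_i\in\mathcal J\ \text{of weight}\ 2\ell-k_i.
\]
On the other hand, by Lemma \ref{finite}(b) the $l$th component of $\Phi$ is a linear combination of the series
\[
q^{h_N-c/24}\sum_{n_1,n_2\ge0}\tr_{N(n_2)}\big(e_{n_1-n_2}e'_{n_2-n_1}\big)\,q_1^{n_1}q_2^{n_2}
\]
with $h_N-c/24\in\mu_l+\N$. By Lemma \ref{vanish}, every component of $q^{-L}\Phi$ has order at least $\ell$. Since $q^{-L}(G_1,\ldots,G_p)$ is invertible over $\C[[q]]$, the same is true of every $\phi_i$. Some $\phi_i$ is nonzero, and for this index Lemma \ref{order} gives $\ell\le(2\ell-k_i)/3$, that is, $\ell\le-k_i$.

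Thus $\ell$ is bounded, $V/\mathcal D$ is finite-dimensional, and $V$ is strongly finitely generated. We can now appeal to \cite{P1}: a rational, strongly finitely generated vertex operator algebra of CFT type whose irreducible modules are $C_1$-cofinite is $C_2$-cofinite. (Theorem 1 of \cite{P2} would serve equally well.) This completes the proof.
\end{proof}

Recall that a rational vertex operator algebra is \emph{holomorphic} if it is its own unique irreducible module. It is then simple and self-dual. If it is of CFT type, it is also $C_1$-cofinite as a module over itself, because $u=u_{(-1)}\one$. We have therefore proved

\begin{cor}
A holomorphic vertex operator algebra of CFT type is $C_2$-cofinite if, and only if, it is tempered. \qed
\end{cor}

\end{document}
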